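\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\def\QQ{\mathbb{Q}}\def\RR{\mathbb{R}}\def\CC{\mathbb{C}}\def\ZZ{\mathbb{Z}}
\def\PP{\mathbb{P}}\def\VV{\mathbb{V}}\def\bS{\mathbb{S}}\def\HH{\mathbb{H}}
\def\CA{\mathscr{A}}\def\CX{\mathscr{X}}\def\CF{\mathscr{F}}
\def\sC{\mathscr{C}}\def\CE{\mathscr{E}}\def\cO{\mathcal{O}}
\def\fP{\mathfrak{P}}\def\fS{\mathfrak{S}}\def\fn{\mathfrak{n}}\def\fz{\mathfrak{z}}
\def\se{\mathsf{e}}\def\sx{\mathsf{x}}\def\sy{\mathsf{y}}
\def\Sh{\mathrm{Sh}}\def\CH{\mathrm{CH}}\def\aj{\mathrm{aj}}\def\ev{\mathrm{ev}}
\def\Sym{\mathrm{Sym}}\def\Gr{\mathrm{Gr}}\def\Ext{\mathrm{Ext}}\def\Res{\mathrm{Res}}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem*{Theorem*}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}

\title{Generically Defined Cycles on Powers of Kummer-Type Varieties}
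\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We disprove the generalized Franchetta conjecture for powers of hyper-K\"ahler varieties. The counterexample is of generalized Kummer type, and comes from a correspondence between the Fermat quartic tenfold and the fourth power of a universal abelian fourfold of Weil type.
\end{abstract}

\section{Introduction}\label{S1}

A cycle on a fiber of a smooth projective family $\CX\to\CF$ is \emph{generically defined} if it is the restriction of a cycle on the total space.\footnote{Varieties are complex. Chow groups and cohomology have rational coefficients unless indicated otherwise, and powers of a family are fiber powers.} The family has the \emph{Franchetta property} if every generically defined cycle which is homologous to zero on a fiber vanishes in the Chow group of that fiber. The name comes from the universal curve, whose only generically defined divisors are multiples of the canonical class. For the square of the universal curve the property already fails in genus at least four, by a theorem of Green and Griffiths~\cite{GG}.

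Hyper-K\"ahler varieties are expected to behave better. Following the discovery of the canonical zero-cycle on a K3 surface~\cite{BV}, O'Grady~\cite{OG1} asked whether the universal polarized K3 surface has the Franchetta property, and Fu, Laterveer and Vial~\cite{FLV1,FLV2} extended the question to higher dimension and to powers. The \emph{generalized Franchetta conjecture}, as stated by Laterveer and Vial \cite[Conjecture~1.5]{LV}, concerns the universal family $\CX\to\CF$ over the moduli stack of a locally complete family of polarized hyper-K\"ahler varieties. It asserts that $\CX^m\to\CF$ has the Franchetta property for every $m\geq1$. This is known for small powers of K3 surfaces of low genus, for the Fano variety of lines on a cubic fourfold and its square, and for the Lehn--Lehn--Sorger--van Straten eightfolds \cite{PSY,FLV1,FLV2}. See \cite{Lu,MSY,Maz} for recent cases and applications. Laterveer and Vial caution that the conjecture is optimistic for large $m$, but we know of no counterexample in the literature. We prove:

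\begin{Theorem*}[Theorem~\ref{thmK}]
Let $M$ be a sufficiently divisible positive integer and $n=M^2-1$. There is a component $\CF$ of the moduli stack of polarized hyper-K\"ahler $2n$-folds of generalized Kummer type, with polarization of Beauville--Bogomolov degree $2M^2$, such that $\CX^m\to\CF$ fails the Franchetta property for all $m\geq12$. In fact, for $X$ very general, the generically defined cycles on $X^{12}$ which are algebraically equivalent to zero span a subspace of $\CH^*(X^{12})$ of uncountable dimension.
\end{Theorem*}

It follows that the Beauville--Voisin--Franchetta conjecture \cite[Conjecture~2]{LV} is also false for these powers.

By work of O'Grady~\cite{OG2} and Markman~\cite{Ma}, the intermediate Jacobian $J^3(X)$ is an abelian fourfold of Weil type, related to $X$ by an algebraic correspondence. Most of this paper is accordingly about the universal Weil fourfold $\CA\to\Sh_\Gamma$ for the field $\QQ(i)$, over an arithmetic quotient of the domain $\mathrm{I}_{2,2}$. Write $\Phi\subset\PP^{11}$ for the Fermat quartic and $\omega$ for a generator of $H^{8,2}(\Phi)$.

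\begin{Theorem*}[Theorems~\ref{thmP} and~\ref{thmW}]
For a suitable congruence subgroup $\Gamma$, there is an algebraic correspondence from $\Phi$ to $\CA^4$ which sends $\omega$ to a nonzero holomorphic $6$-form. The family $\CA^4\to\Sh_\Gamma$ fails the Franchetta property in codimension $4$.
\end{Theorem*}

The correspondence is the heart of the matter. If a differential on an elliptic curve has twelve simple poles and three zeros of order four, the fourth roots of its residues give a point of $\Phi$. Moving the zeros sweeps out a plane. When eight of the poles are paired off by a $2$-torsion point, these planes are parametrized by fourth powers of curves whose Jacobians contain Weil fourfolds, essentially the curves of Paranjape~\cite{Pa}. In Section~\ref{S3} we compute the Abel--Jacobi form of this family of planes and show that it does not vanish.\footnote{For Abel--Jacobi forms on varieties of lines on hypersurfaces, see \cite{KMM}.} We then use the correspondence twice. It first carries complex multiplication cycles from special fibers of $\CA^4$ to $\Phi$, and then carries them back to the whole of $\CA^4$. That they remain nontrivial on the total space is shown by adapting an argument of Schoen~\cite{Sc} (see also~\cite{Li}).

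One must still exclude that the resulting cycles are supported over divisors of the base. This is done in Section~\ref{S2} with infinitesimal invariants, which Kostant's theorem~\cite{Ko} computes on every \'etale neighborhood of $\Sh_\Gamma$. That technique is due to Nori~\cite{No} and Fakhruddin~\cite{Fa} for the Siegel domain, and to Keast and Kerr~\cite{KK} for general Hermitian domains. Here Kostant's theorem leaves one component in degree two, and we control its sections with the Ax--Lindemann theorem. The passage to varieties of Kummer type, in Section~\ref{S4}, requires us to remove the level structure. We encode it in the graphs of four automorphisms of $X$, which accounts for eight of the twelve factors.

No unproved conjecture is used. On the other hand, we do not make $M$ explicit, and we do not settle either the case $m=1$ of the conjecture or the case of powers of K3 surfaces. It would be interesting to know the least power for which it fails.

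\section{Infinitesimal invariants and a nonvanishing criterion}\label{S2}

The goal of this section is Proposition~\ref{crit}, which says that certain cycles on $\CA^4$ cannot vanish on the very general fiber. Sections~\ref{S2.1} and~\ref{S2.2} collect standard material.

\subsection{Extension classes of cycles}\label{S2.1}

By a \emph{realization} we mean a rational mixed Hodge structure $H$ with continuous actions of $\mathrm{Gal}(\bar k/k)$ on all $H\otimes\QQ_\ell$ preserving the weight filtration. Here $k\subset\CC$ is a finitely generated field, which may be enlarged at will. Realizations form an abelian category, in which all $\Ext$ groups will be taken. If $Z$ is smooth and $z\in\CH^p(Z)$ is homologous to zero, the localization sequence for the support of $z$ gives
\[
\aj(z)\in\Ext^1\big(\QQ,H^{2p-1}(Z)(p)\big).
\]
This class is compatible with pullback, proper pushforward and intersection with cycles. For $Z$ projective, its Hodge component is the Abel--Jacobi image of $z$ (see \cite[Section~9]{Ja} and \cite{Hu}).

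We shall use that $W_kH^k(Z)$ is a semisimple realization. Indeed, it is a quotient of $H^k$ of a smooth projective compactification, which has a polarization that is a morphism of realizations.

\subsection{Weil fourfolds and $\fn$-cohomology}\label{S2.2}

Let $K=\QQ(i)$, let $V$ be the split Hermitian space of dimension $4$ over $K$, and put $G=\mathrm{SU}(V)$. The symmetric domain $D$ of $G$ is the unit ball in $M_2(\CC)$ for the operator norm. The group $G$ is simply connected and quasi-split of $\QQ$-rank two, and $G(\RR)$ is not topologically simply connected. Hence every arithmetic subgroup $\Gamma\subset G(\QQ)$ is a congruence subgroup \cite{Ra,PR}. We always take $\Gamma$ neat.

The variety $\Sh_\Gamma=\Gamma\backslash D$ carries an abelian scheme $\CA$, unique up to isogeny, whose $H^1$ is the local system $\VV$ attached to $V$. The action of $K$ splits $\VV_\CC=\VV_+\oplus\VV_-$, each summand having Hodge numbers $(2,2)$. Set
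\[
\bS:=\Sym^4_K\VV,\qquad \bS_\CC=\bS_+\oplus\bS_-,\qquad \bS_\pm=\Sym^4\VV_\pm .
\]

An \emph{\'etale neighborhood} is a connected variety $U$ with an \'etale map to $\Sh_\Gamma$. Multiplication by integers splits the Leray spectral sequence of $\CA^4_U\to U$, so $H^k(U,\bS)$ is a summand of $H^{k+4}(\CA^4_U)$. The projector onto these summands is induced by a rational combination $\se$ of pullbacks along diagonal isogenies $(\alpha_1,\dots,\alpha_4)$, $\alpha_j\in K^\times$, and permutations of the factors. It therefore acts on Chow groups as well. Another such combination $\mathsf{j}$ acts as $\pm i$ on $\bS_\pm$.

Let $C^\bullet$ be the algebraic de Rham complex of $\bS$ on $U$, filtered by $F^pC^k=\Omega^k_U\otimes\mathcal{F}^{p-k}$. The Hodge filtration on $H^k(U,\bS)$ is computed by the logarithmic version of this complex \cite{Sa}. In particular, $F^pH^k(U,\bS)$ lies in the image of $\HH^k(U,F^pC^\bullet)$.

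At a point, write $\VV_+=F\oplus Q$ with $F$ of type $(1,0)$ and $Q$ of type $(0,1)$. The tangent space is $\fn=\mathrm{Hom}(F,Q)$, and the graded complex of $\bS_+$ is the complex computing $H^*(\fn,\Sym^4(F\oplus Q))$ \cite[Section~2.4]{KK}.

\begin{Proposition}\label{kostant}
The cohomology sheaf $\mathcal{H}^k(\Gr^p_FC^\bullet)$ vanishes unless
\[
(k,p)=(0,0),\ (1,1),\ (2,2),\ (2,6),\ (3,7),\ (4,8).
\]
For $\bS_+$, the piece with $(k,p)=(2,6)$ is the subbundle
\[
\mathcal{K}=\Sym^6F\otimes\det Q^*\ \subset\ \Sym^4F\otimes\big(\Sym^2F\otimes\det Q^*\big)\ \subset\ \mathcal{F}^4\otimes\Omega^2 .
\]
\end{Proposition}

\begin{proof}
Kostant's theorem \cite[Theorem~5.14]{Ko} says that $H^k(\fn,V^\lambda)$ is the sum of the irreducible modules for the Levi factor with highest weights $w(\lambda+\rho)-\rho$, where $w$ runs over the minimal coset representatives of length $k$. List the weights of $Q$ first and take $\rho=(3,2,1,0)$. Then $\lambda+\rho=(7,2,1,0)$, and its six shuffles give
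\[
\begin{array}{c|c|c|c|c}
k=0&1&2&3&4\\ \hline
(4,0;0,0)&(4,-1;1,0)&(4,-2;1,1),\ (-1,-1;6,0)&(-1,-2;6,1)&(-2,-2;6,2).
\end{array}
\]
The index $p$ is the total degree in $F$, that is, the sum of the last two entries. The same computation applies to $\bS_-$.
\end{proof}

\subsection{Cohomology of \'etale neighborhoods}\label{S2.3}

Call a prime divisor of $\Sh_\Gamma$ \emph{null} if its conormal vector in $F\otimes Q^*$ has rank one at every smooth point.

\begin{Lemma}\label{null}
There are no null divisors on $\Sh_\Gamma$.
\end{Lemma}

\begin{proof}
Let $Z$ be one, with local equation $t$ in $D\subset M_2(\CC)$. The determinant is a quadratic form $q$ on covectors with constant coefficients, and $q(dt)=ht$ for some function $h$. Put $\xi=q(dt,\cdot)$. Along $t=0$ this vector field is tangent to $Z$, and differentiating $q(dt)=ht$ gives $2\partial_\xi(dt)=h\,dt$. So $\xi$ keeps its direction along its integral curves, which are therefore pieces of lines.

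The Ax--Lindemann theorem \cite{KUY} says that the maximal irreducible algebraic subsets of the preimage of $Z$ in $D$ are weakly special. Hence each smooth point of $Z$ lies on a positive-dimensional weakly special subvariety contained in $Z$. As $G$ is simple, such a point is not Hodge generic. By countability $Z$ lies in a proper special subvariety, so it is special and thus totally geodesic. Its tangent space is then closed under the triple product $xy^*z+zy^*x$. But in suitable coordinates this tangent space is $\{x_{21}=0\}$, and the triple product of $e_{22},e_{12},e_{11}$ is $e_{21}$.
\end{proof}

\begin{Theorem}\label{gap}
Let $U\to\Sh_\Gamma$ be an \'etale neighborhood. Then
\begin{enumerate}
\item[$(i)$] $H^1(U,\bS)=0$;
\item[$(ii)$] $F^3H^2(U,\bS)=F^6H^2(U,\bS)$;
\item[$(iii)$] every class in $F^6H^2(U,\bS)$ is pulled back from $F^6H^2(\Sh_{\Gamma'},\bS)$, for some $\Gamma'\subset\Gamma$ of finite index and some lift $U\to\Sh_{\Gamma'}$.
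\end{enumerate}
\end{Theorem}

\begin{proof}
By Proposition~\ref{kostant}, $\HH^1(U,F^2C^\bullet)=0$. So $F^2H^1(U,\bS)=0$, and $(i)$ follows because the weights are at least $5$.

The proposition also shows that $F^6C^\bullet\subset F^3C^\bullet$ is a quasi-isomorphism. A class in $F^3H^2(U,\bS_+)$ is therefore represented by an algebraic section $\varphi$ of $\mathcal{K}$ over $U$ with $\nabla\varphi=0$. Regard $\varphi$ as a multivalued meromorphic section over $\Sh_\Gamma$. At a general point of a prime divisor $\{t=0\}$, expand a branch of it in a holomorphic frame of $\mathcal{K}$ as a Puiseux series $\sum t^\alpha\varphi_\alpha$. Suppose that an exponent outside $\ZZ_{\geq0}$ occurs, and let $\alpha$ be the least one. The coefficient of $t^{\alpha-1}$ in $\nabla\varphi$ gives $dt\wedge\varphi_\alpha=0$.

By Lemma~\ref{null}, $dt$ has rank two. A $2$-form killed by $dt$ is decomposable, with $dt$ as a factor. The decomposable elements of $\Sym^2F\otimes\det Q^*$ are the $(f\otimes q_1)\wedge(f\otimes q_2)$, all of whose factors have rank one. So $dt\wedge$ is injective on $\mathcal{K}$, and $\varphi_\alpha=0$, a contradiction.

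Thus $\varphi$ has neither poles nor branching in codimension one. By purity of the branch locus, the subfield of $\CC(U)$ generated over $\CC(\Sh_\Gamma)$ by the coefficients of $\varphi$ is the function field of a finite \'etale cover $\Sh_{\Gamma'}$, on which $\varphi$ is regular. The Baily--Borel boundary has codimension $3$. So by the Koecher principle \cite{La}, $\varphi$ extends to a section of the canonical extension of $\mathcal{F}^4\otimes\Omega^2$ on a smooth toroidal compactification. This means that it has logarithmic poles \cite{Mu}, and its class lies in $F^6H^2(\Sh_{\Gamma'},\bS)$. The same argument applies to $\bS_-$, which proves $(ii)$ and $(iii)$.
\end{proof}

\subsection{The criterion}\label{S2.4}

Let $\Phi=\{\sum_{p=1}^{12}w_p^4=0\}\subset\PP^{11}$. The group $\mu_4^{12}$ acts on $H^{10}(\Phi,\CC)$. The eigenspaces for the product character $\mu_4^{12}\to\mu_4$ and for its inverse are lines, of types $(8,2)$ and $(2,8)$ \cite{Sh}. They span a rational Hodge structure $\Psi$ of rank two, cut out by an algebraic projector. We fix a generator $\omega$ of $\Psi^{8,2}$. Permuting the coordinates changes $\omega$ at most by a sign.

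\begin{Proposition}\label{crit}
Let $Y$ be a smooth projective curve, and let $\xi\in\CH^6(\Phi\times Y)$ be homologous to zero, with $\aj(\xi)$ a nonzero element of the summand $\Ext^1(\QQ,\Psi\otimes H^1(Y)(6))$. Let $U\to\Sh_\Gamma$ be an \'etale neighborhood, and let $\fP\in\CH^8(\Phi\times\CA^4_U)$ satisfy $\se\,\fP_*\omega\neq0$. Then the cycle
\[
z=\fP_*\xi\in\CH^4(\CA^4_U\times Y)
\]
is nonzero on the fiber over a very general point of $U\times Y$.
\end{Proposition}

\begin{proof}
We may shrink $U$ freely, since $F^6H^6(\CA^4_U)$ consists of logarithmic $6$-forms and so injects under restriction. Suppose the conclusion fails. Then $z$ vanishes over the generic point of $U\times Y$. Apply the localization sequence on the curve $Y_{\CC(U)}$ and shrink $U$. This gives
\[
z=\sum_j\iota_{j*}z_j,\qquad z_j\in\CH^3(\CA^4_{U_j}),
\]
where the $U_j\subset U\times Y$ are finite and \'etale over $U$, and the $\iota_j$ are the inclusions.

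The class of $\se z_j$ is a Hodge class of type $(3,3)$ in $H^2(U_j,\bS)$, so it vanishes by Theorem~\ref{gap}$(ii)$. By Theorem~\ref{gap}$(i)$, $\se$ kills $H^5(\CA^4_{U_j})$. Hence $\aj(\se^2z_j)=0$ for all $j$, and $\aj(\se^2z)=0$.

Write $H=H^2(U,\bS)$. One K\"unneth component of $\aj(\se^2z)$ is the image of $\aj(\xi)$ under
\[
\Ext^1\big(\QQ,\Psi\otimes H^1(Y)(6)\big)\to\Ext^1\big(\QQ,W_6H\otimes H^1(Y)(4)\big)\to\Ext^1\big(\QQ,H\otimes H^1(Y)(4)\big).
\]
The first map is induced by $\se\,\fP_*\colon\Psi(2)\to W_6H$. This is nonzero with simple source and semisimple target, hence split injective. The kernel of the second map comes from classes of type $(4,4)$ in $(H/W_6H)\otimes H^1(Y)$. There are none, because $\Gr^3_FH=\Gr^4_FH=0$. So $\aj(\xi)=0$, contrary to hypothesis.
\end{proof}

\section{Planes on the Fermat quartic}\label{S3}

We now construct the two inputs of Proposition~\ref{crit}. The correspondence $\fP$ occupies Sections~\ref{S3.1}--\ref{S3.3}, and the cycle $\xi$ is obtained from it in Section~\ref{S3.4}.

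\subsection{Residues and planes}\label{S3.1}

Let $E=\CC/(\ZZ+\ZZ\tau)$, and let $\theta$ be the odd Jacobi theta function, so that
\[
\theta(z+1)=-\theta(z),\qquad\theta(z+\tau)=-e^{-\pi i\tau-2\pi iz}\theta(z).
\]
We view sections of line bundles on $E$ as theta functions, and a prime denotes $d/dz$. Let $L$ have degree $3$, write $L_k=H^0(E,L^k)$, and let $P\in L_4$ have a reduced divisor $\Delta$. For $s\in L_1$, the residue theorem applied to $s^4dz/P$ reads
\[
\sum_{p\in\Delta}s(p)^4/P'(p)=0 .
\]
So the map $s\mapsto\big(s(p)/P'(p)^{1/4}\big)_{p\in\Delta}$ embeds $\PP(L_1)$ as a plane in $\Phi$. The pair $(\Delta,L)$ determines this plane up to the action of $\mu_4^{12}\rtimes\fS_{12}$. A family of planes in $\Phi$ sends $\omega$ to a holomorphic $6$-form on its base, the \emph{Abel--Jacobi form} of the family.

Put $\eta=\frac12$, and let $\pi\colon E\to E'=E/\langle\eta\rangle$ be the quotient map. Given $b_1,\dots,b_4$ with $\sum b_j=0$ and $y_1,\dots,y_4$, set $x_i=2y_i$ and $\lambda=\sum y_i$, and take
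\begin{equation}\label{data}
\Delta=\sum_{j=1}^4[b_j]+\sum_{i=1}^4\big([x_i]+[x_i+\eta]\big),\qquad L=\cO(2[0]+[\lambda]).
\end{equation}
Then $L^4\cong\cO(\Delta)$. Let $r_p$ be the residue at $p$ of $s^4dz/P$ for $s=\theta(z)^2\theta(z-\lambda)$. Let $f$ be a function on $E'$ with divisor $\sum[\pi b_j]-4[0]$.

\begin{Lemma}\label{fourth}
For fixed $\tau$ and $b$, the rational function $\prod_{p}(r_p/r_{b_1})\cdot\prod_if(x_i)^2$ of $y\in E^4$ is a fourth power.
\end{Lemma}

\begin{proof}
Lift the points to $\CC$ with $\sum b_j=0$, and take $P=\prod\theta(z-p)$. With $\vartheta(x)=\theta(x)\theta(x+\frac12)$ we may take $f(x)=\prod_j\vartheta(x-b_j)/\vartheta(x)^4$. Up to a constant,
\[
\prod_pP'(p)=\prod_{p<q}\theta(p-q)^2=\prod_{i<k}\vartheta(x_i-x_k)^4\prod_if(x_i)^2\vartheta(x_i)^8 .
\]
So our function is a constant times $\Theta^4$, where
\[
\Theta=r_{b_1}^{-3}\prod_ps(p)\prod_{i<k}\vartheta(x_i-x_k)^{-1}\prod_i\vartheta(x_i)^{-2}.
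\]
We must check that $\Theta$ is periodic. Up to a constant it has the form $\prod\theta(l_\alpha(y)+c_\alpha)^{n_\alpha}$ with integral linear forms $l_\alpha$. Put $q(y)=\sum n_\alpha(l_\alpha(y)+c_\alpha)^2$. For $e\in\ZZ^4$, translation by $e$ multiplies $\Theta$ by the sign $(-1)^{\sum n_\alpha l_\alpha(e)^2}$. Translation by $\tau e$ multiplies it by the same sign and by $\exp(-\pi i(q(y+\tau e)-q(y))/\tau)$.

Write $X_k=\sum x_i^k$. Modulo constants, the first two factors of $\Theta$ together contribute $12X_2-2X_1^2+4X_1$ to $q$. The third contributes $-8X_2+2X_1^2-\sum_{i<k}(x_i-x_k)$, and the fourth $-4X_2-2X_1$. Hence
\[
q=2X_1-\sum_{i<k}(x_i-x_k)+\text{const}.
\]
This has no quadratic part, and its coefficients in $y$ are even. So all the multipliers equal $1$.
\end{proof}

Let $B$ be a smooth connected fourfold, \'etale over the moduli space of the data $(E,\eta,b)$. We shall replace $B$ by connected \'etale $B$-schemes without comment. Let $\sC\to B$ be the family of smooth projective curves
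\[
C\colon\ v^2=f(2y),\qquad y\in E .
\]
The cover $C\to E'$ is branched at the four points $\pi b_j$. It is Galois with group $H=H_0\times\langle\iota\rangle$, where $H_0=\langle\frac14,\frac\tau2\rangle\cong\ZZ/4\times\ZZ/2$ translates $y$ and $\iota$ changes the sign of $v$. By Lemma~\ref{fourth} we may write
\[
\prod_p(r_p/r_{b_1})=(\Theta/v_1v_2v_3v_4)^4\quad\text{on }\sC^4,
\]
with $\Theta$ a rational function of the point of $B$ and of $y$.

Over a dense open subset of $\sC^4$, the solutions of
\[
w_p^4=r_p/r_{b_1},\qquad\prod_pw_p=\Theta/v_1v_2v_3v_4
\]
form a torsor under the kernel of the product character $\mu_4^{12}\to\mu_4$. This torsor parametrizes the planes $\{(w_p\tilde s(p)/s(p))_p:\tilde s\in L_1\}$. The kernel fixes $\omega$, so the Abel--Jacobi form descends to a $6$-form $\varpi$ on an open subset of $\sC^4$. Pushing the family of planes forward and taking its closure, we see that $\varpi$ is the image of $\omega$ under an algebraic correspondence. In particular it is holomorphic on a smooth compactification of $\sC^4$.

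\begin{Lemma}\label{chars}
We have $\varpi=\sum_\chi\varpi_\chi$, where $\chi$ runs over the characters of $H$ with $\chi(\iota)=-1$ and $H^4$ acts on $\varpi_\chi$ by $\chi^{\boxtimes4}$. The group $\fS_4$ acts on each $\varpi_\chi$ by a character.
\end{Lemma}

\begin{proof}
Changing the sign of one $v_i$ changes the sign of $\prod w_p$, and hence of $\varpi$. More generally, an automorphism of $\sC^4$ over $B$ which preserves $(\Delta,L)$ multiplies $\varpi$ by a constant. This applies to $\fS_4$, and to the elements of $H_0^4$ with sum zero.

It follows that for all characters $\chi_1\boxtimes\dots\boxtimes\chi_4$ occurring in $\varpi$ the ratio $c_{ik}=\chi_i/\chi_k$ is the same. By the symmetry under $\fS_4$ it is also independent of the pair $i\neq k$. Then $c_{13}=c_{12}c_{23}$ forces $c_{ik}=1$.
\end{proof}

\subsection{The main calculation}\label{S3.2}

For a point $q$, let $\ell_q\in L_1^*$, $e_q\in L_3^*$ and $\ev_q\in L_4^*$ denote evaluation at $q$. Primes on these symbols denote evaluation of derivatives. On the plane $\PP(L_1)$ there is an exact sequence
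\begin{equation}\label{normal}
0\to\mathcal{N}\to L_3^*\otimes\cO(1)\to\cO(4)\to0,
\end{equation}
in which $e\in L_3^*$ is sent to the cubic $s\mapsto e(s^3)$. Let $\epsilon\in H^1(\mathcal{N}(-4))$ be its extension class. Each $\phi\in L_4^*$ gives a section $\nu_\phi\in H^0(\mathcal{N})\subset L_1^*\otimes L_3^*$, defined by
\[
\nu_\phi(s,R)=\phi(sR'-3s'R).
\]
Define $W_L\in\bigwedge^6L_4$, up to a nonzero scalar, by
\[
W_L(\phi_1,\dots,\phi_6)=\epsilon^2\wedge\nu_{\phi_1}\wedge\dots\wedge\nu_{\phi_6}\in H^2(\det\mathcal{N}\otimes\cO(-8))\cong H^2(\cO(-3))\cong\CC .
\]
If $\ell_{q_1},\ell_{q_2},\ell_{q_3}$ are independent, the sections $e_{q_i}/\ell_{q_i}^3$ split \eqref{normal} on the open cover $\{\ell_{q_i}\neq0\}$. Computing $\epsilon^2$ in \v{C}ech cohomology gives
\begin{equation}\label{cech}
W_L(\phi_1,\dots,\phi_6)=\Res\frac{e_{q_1}\wedge e_{q_2}\wedge e_{q_3}\wedge\nu_{\phi_1}\wedge\dots\wedge\nu_{\phi_6}}{(\ell_{q_1}\ell_{q_2}\ell_{q_3})^3}.
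\end{equation}
Here $\Res$ is the coefficient of $(\ell_{q_1}\ell_{q_2}\ell_{q_3})^{-1}$ divided by $\det(\ell_{q_1},\ell_{q_2},\ell_{q_3})$.

\begin{Lemma}\label{form}
Keep $E$ fixed and let the twelve points of $\Delta$ move, with $L$ moving accordingly. Identify the tangent vector $\partial/\partial p$ with $\phi_p=\ev_p/P'(p)\in L_4^*$. Then the Abel--Jacobi form at $(\Delta,L)$ is a nonzero multiple of the pullback of $W_L$.
\end{Lemma}

\begin{proof}
Rescale the coordinates so that $\Phi$ has equation $\sum w_p^4/P'(p)=0$ and the plane is $s\mapsto(s(p))_p$. The pairing $\langle w,R\rangle=\sum w_pR(p)/P'(p)$ identifies $\CC^{12}/L_1$ with $L_3^*$. The derivative of the quartic at $s$ in the direction $w$ is $4\langle w,s^3\rangle$. So $\mathcal{N}$ is the normal bundle of the plane in $\Phi$.

By Griffiths' description of the cohomology of a hypersurface, $\omega\in H^2(\Omega^8_\Phi)=H^2((\bigwedge^2T_\Phi)(-8))$ is a multiple of the square of the extension class of $0\to T_\Phi\to T_{\PP^{11}}|_\Phi\to\cO(4)\to0$. That class maps to $\epsilon$ on the plane. Hence the value of the Abel--Jacobi form on six normal fields is a fixed nonzero multiple of their product with $\epsilon^2$.

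It remains to find the normal field $\nu$ when one point $p_0$ moves to $p_0+t$. Take $P=\prod\theta(z-p)$ and carry $s$ along as $s(z-t/12)$. Put $\zeta=\theta'/\theta$ and $\kappa=\sum_{p\neq p_0}\zeta(p_0-p)$. Then
\[
\sigma=\tfrac14\zeta(z-p_0)s-\tfrac1{12}s'
\]
is a meromorphic section of $L$. Differentiating $s(p)/P'(p)^{1/4}$ shows that $\nu(s)$ has coordinate $\sigma(p)$ at $p\neq p_0$, and $\frac{11}{12}s'(p_0)-\frac\kappa4s(p_0)$ at $p_0$. The residue of $\sigma R\,dz/P$ at $p_0$ is $(\frac14sR'-\frac\kappa4sR+\frac16s'R)(p_0)/P'(p_0)$. The residue theorem now gives
\[
\langle\nu(s),R\rangle=-\tfrac14(sR'-3s'R)(p_0)/P'(p_0),
\]
that is, $\nu=-\frac14\nu_{\phi_{p_0}}$.
\end{proof}

\begin{Lemma}\label{contract}
Let $s_0\in L_1$ vanish at three distinct points $u,w,r$, and let $\sx,\sy$ be Weierstrass coordinates on $E$ with poles at $r$. The contraction of $W_L$ with $\ev_u,\ev_u',\ev_w,\ev_w'$ is a nonzero multiple of
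\[
s_0^4\sx'\wedge s_0^4\sy'\in\textstyle\bigwedge^2L_4 .
\]
\end{Lemma}

\begin{proof}
We evaluate the contraction on $\ev_q$ and $\phi$, for $q$ general, using \eqref{cech} with the points $u,w,q$. We have
\[
e_q\wedge\nu_{\ev_q}=\ell_q\,e_q\wedge e_q',\qquad e_u\wedge\nu_{\ev_u}\wedge\nu_{\ev_u'}=\ell_u^2\,e_u\wedge e_u'\wedge e_u'',
\]
and similarly for $w$. So up to sign the value is
\[
\Res\frac{e_u\wedge e_u'\wedge e_u''\wedge e_w\wedge e_w'\wedge e_w''\wedge e_q\wedge e_q'\wedge\nu_\phi}{\ell_u\ell_w\ell_q^2}.
\]
The numerator is linear in $s$, and taking the coefficient amounts to evaluating it at $s_0/s_0(q)$. Moreover $\det(\ell_u,\ell_w,\ell_q)$ is a nonzero constant times $s_0(q)$.

The first six functionals are independent, with common kernel $s_0^3\langle1,\sx,\sy\rangle\subset L_3$. On an element $s_0^3g$ of this kernel, $\nu_\phi(s_0,s_0^3g)=\phi(s_0^4g')$. Up to a nonzero constant the value is therefore
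\[
\frac{s_0(q)^6}{s_0(q)^2}\det\begin{pmatrix}1&\sx(q)&\sy(q)\\0&\sx'(q)&\sy'(q)\\0&\phi(s_0^4\sx')&\phi(s_0^4\sy')\end{pmatrix},
\]
as claimed.
\end{proof}

\begin{Proposition}\label{main}
There is a character $\chi$ of $H$ with $\chi(\iota)=\chi(\eta)=-1$ and $\varpi_\chi\neq0$.
\end{Proposition}

\begin{proof}
By Lemma~\ref{chars}, it is enough to show that $\varpi$ is not invariant under $y_1\mapsto y_1+\eta$. This substitution fixes $\Delta$, and replaces $L$ by $L^\sharp=L([\eta]-[0])$, which has the same fourth power.

Write $t$ for translation by $\eta$, and $x=\sum[\pi x_i]$. The directions in $\sC^4$ along which $E$ is fixed correspond to the span of the $\phi_{b_j}-\phi_{b_k}$ and the $\phi_{x_i}+\phi_{x_i+\eta}$. We have $\phi_p(Pg)=\Res_p\,g\,dz$, and so $\sum\phi_p=0$. The annihilator of this span is therefore
\[
I=\big\{Pg\ :\ g\in H^0(E,\cO(\pi^*x)),\ g+t^*g\text{ constant}\big\}\subset L_4 .
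\]
By Lemma~\ref{form}, it suffices to prove that for general data
\begin{equation}\label{indep}
W_L\text{ and }W_{L^\sharp}\text{ are linearly independent in }\textstyle\bigwedge^6(L_4/I).
\end{equation}

The space $I$ has dimension $5$ whether or not $\Delta$ is reduced. So \eqref{indep} is an open condition on the variety of all $(b,x,L)$ with $L^4\cong\cO(\sum[b_j]+\pi^*x)$. This variety is irreducible, being parametrized by $(b,y)\in\CC^8$ with $\lambda=\sum y_i+\frac14\sum b_j$. Each of its points is a translate of one of the form \eqref{data}. Hence one example suffices.

Write $E$ as $\sy^2=\sx(\sx^2+a\sx+1)$ with $\eta=(0,0)$, so that $t^*\sx=1/\sx$ and $t^*\sy=-\sy/\sx^2$. Take $b=(u,u,w,w)$ with $u,w$ general, and $L=\cO([u]+[w]+[0])$, with $s_0$ its canonical section. The section of $L^\sharp$ with divisor $[u]+[w]+[\eta]$ has fourth power $\sx^2s_0^4$. Dividing by $s_0^4$, we identify the sections of $L^4$ vanishing doubly at $u$ and $w$ with
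\[
\mathcal{L}=H^0\big(E,\cO(2[u]+2[w]+4[0])\big).
\]
By Lemma~\ref{contract}, the contractions of $W_L$ and $W_{L^\sharp}$ with $\ev_u,\ev_u',\ev_w,\ev_w'$ are nonzero multiples of
\[
\sy\wedge g\quad\text{and}\quad\sy\wedge g^\sharp,\qquad\text{where }g=3\sx^2+2a\sx+1,\quad g^\sharp=\sx^2t^*g=\sx^2+2a\sx+3 .
\]

Put $\rho(z)=\sx(z-u)\sx(z-w)$. The map $\psi\mapsto\rho\,\sx^2t^*\psi$ is an involution of $\mathcal{L}$ lifting $t$, with eigenspaces $\mathcal{L}^\pm$ of dimension $4$. Choose $P\in\mathcal{L}^+$ general, and define $x$ by $\mathrm{div}(P)=\sum[b_j]+\pi^*x$, viewing $P$ as a section of $L^4$. Then $I=\mathcal{L}^-\oplus\CC P$. In particular the four contracting functionals kill $I$, so it is enough to show that $\sy,g,g^\sharp$ are independent modulo $I$.

Up to a factor of $2$, the projections of $\sy$, $g+g^\sharp$ and $g-g^\sharp$ to $\mathcal{L}^+$ are
\[
(1-\rho)\sy,\qquad4(1+\rho)(\sx^2+a\sx+1),\qquad2(1-\rho)(\sx^2-1).
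\]
These functions are independent when $u=w=0$, where $\rho=\sx^2$. So they are independent for general $u,w$. Since $\dim\mathcal{L}^+=4$, they remain so modulo a general $P$. This proves \eqref{indep}.
\end{proof}

\subsection{Passage to Weil fourfolds}\label{S3.3}

\begin{Theorem}\label{thmP}
There are a congruence subgroup $\Gamma\subset G(\QQ)$ and a cycle $\fP\in\CH^8(\Phi\times\CA^4)$ such that $\varphi:=\fP_*\omega$ is a nonzero element of $F^6H^2(\Sh_\Gamma,\bS_+)$.
\end{Theorem}

\begin{proof}
Let $\chi$ be as in Proposition~\ref{main}. It has order $4$, and $\chi^2$ defines a nontrivial \'etale double cover of $E'$.\footnote{The quotient $C/\ker\chi$ is a curve of genus five of the kind considered in \cite{Pa}.} The $(\chi+\bar\chi)$-part of $H^1(C)$ is a $K$-vector space. It is the $H^1$ of an abelian subvariety $A$ of the Jacobian of $C$.

The direct image of $K_C$ on $E'$ has eigensheaves $N_\chi$ and $N_{\bar\chi}$. They have degree $2$, their product is $\cO(\sum[\pi b_j])$, and they differ by the nontrivial $2$-torsion bundle attached to $\chi^2$. So $H^1(C)_\chi$ has Hodge numbers $(2,2)$. As $H$ is a $2$-group, the Hermitian form on $H^1(A)$ is unimodular over $\ZZ[i,\frac12]$. Its determinant is then a positive unit of $\ZZ[\frac12]$, hence a norm from $K$. By the classification of Hermitian forms, $H^1(A)\cong V$.

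We thus obtain a period map $B\to\Sh_\Gamma$ for some $\Gamma$, with $H^1(C)_\chi=\VV_+$. Its codifferential is the multiplication map
\[
H^0(N_\chi)\otimes H^0(N_{\bar\chi})\to H^0\big(E',\cO(\textstyle\sum[\pi b_j])\big).
\]
By the base-point-free pencil trick its kernel is $H^0(N_{\bar\chi}\otimes N_\chi^{-1})=0$. So we may assume that $B$ is an \'etale neighborhood of $\Sh_\Gamma$.

The form $\varpi_\chi$ is holomorphic on a compactification. It therefore has a nonzero class in the $\chi^{\boxtimes4}$-part of $F^6H^6(\sC^4)$, which is $F^6H^2(B,\VV_+^{\otimes4})$. Being an eigenvector for $\fS_4$, this class has coefficients in $\bS_+$ or in $\bigwedge^4\VV_+$. The latter is of type $(2,2)$ and contributes nothing to $F^6$.

Compose the correspondence defining $\varpi$ with the fourth power of the Poincar\'e divisor on $C\times A$, and then with $\se$. We get $\fP_0\in\CH^8(\Phi\times\CA^4_B)$ such that $\fP_{0*}\omega\in F^6H^2(B,\bS)$ has nonzero $\bS_+$-component $\varphi$. If $\gamma\in\mu_4^{12}$ acts on $\omega$ by $i$, then $\frac12(\fP_0-\mathsf{j}\circ\fP_0\circ\gamma)$ sends $\omega$ exactly to $\varphi$.

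By Theorem~\ref{gap}$(iii)$ we may shrink $\Gamma$ so that $\varphi$ is pulled back from $\Sh_\Gamma$. Shrink $B$ so that it is finite over an open subset of $\Sh_\Gamma$. Push the cycle forward, divide by the degree and take the closure. The resulting $\fP$ sends $\omega$ to a $6$-form which equals $\varphi$ on an open set, and hence everywhere.
\end{proof}

\subsection{Complex multiplication cycles}\label{S3.4}

From now on $\Gamma$, $\fP$ and $\varphi$ are as in Theorem~\ref{thmP}. The next proof follows Schoen's method~\cite{Sc} of playing small Abel--Jacobi images against a Galois-theoretic bound on torsion.

\begin{Proposition}\label{xi}
There are a smooth projective curve $Y$ and a cycle $\xi\in\CH^6(\Phi\times Y)$, homologous to zero, such that $\aj(\xi)$ is a nonzero element of $\Ext^1(\QQ,\Psi\otimes H^1(Y)(6))$.
\end{Proposition}

\begin{proof}
\emph{Step 1: restriction to a product of modular curves.} Split $V=V_1\oplus V_2$ into orthogonal hyperbolic planes, so that $\mathrm{SU}(V_j)\cong\mathrm{SL}_2$. This gives a map $Y^\circ\times Y^\circ\to\Sh_\Gamma$, where $Y^\circ$ is a modular curve of suitable full level with universal elliptic curve $\CE$. There is a homomorphism $\CE\times Y^\circ\to\CA$ over this map which induces the projection of $\VV_+$ onto its first summand.

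Pull $\varphi$ back to $\CE^4\times Y^\circ$. Pointwise $\varphi$ is a binary sextic, by Proposition~\ref{kostant}. The pullback is a nonzero multiple of its coefficient of $f_1^5f_2$, in a basis $f_1,f_2$ of $F$ adapted to the splitting. The group $G(\QQ)$ is dense in $G(\RR)$. So if the pullback vanished for every rational splitting, this coefficient would vanish at every point in every orthonormal basis. Since $\Sym^6F$ is irreducible, $\varphi$ would be zero. We may therefore assume that the pullback is nonzero.

Let $W$ and $Y$ be smooth compactifications of $\CE^4$ and $Y^\circ$ over a number field. Pull $\fP$ back, take its closure in $\Phi\times W\times Y$, and compose with the projector onto $\Psi$. We regard the result as a correspondence $u$ from $W$ to $\Phi\times Y$. After scaling, it induces a map of lattices
\[
u_*\colon H^5(W,\ZZ(3))\to H_\ZZ:=H^{11}(\Phi\times Y,\ZZ(6))
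\]
with image in $\Psi\otimes H^1(Y)(6)$. We have $F^6(\Psi\otimes H^1(Y))=\omega\otimes H^1(Y,\CC)$. So the transpose $u^*$ sends $F^6H^{11}(\Phi\times Y)$ into $H^{5,0}(W)$, and it is nonzero there by our choice of splitting.

\emph{Step 2: small Abel--Jacobi images.} For an integer $d\geq1$, the fiber of $\CE$ over $\tau=d\sqrt{-1}$ has the endomorphisms $\pm d\sqrt{-1}$. Let $Z_d\in\CH^3(W)$ be the exterior square of the difference of their graphs. In the basis $a=1$, $b=\tau$ of $H_1$, its class in the fiber is $4(d^2a\otimes a+b\otimes b)^{\otimes2}$, a quadratic polynomial in $d^2$. Put
\[
\fz_c=\sum_{m=1}^4n_mZ_{mc},\qquad(n_1,n_2,n_3,n_4)=(7,-14,9,-2).
\]
We have $\sum n_mm^{2k}=0$ for $k=0,1,2$. So $\fz_c$ bounds an integral chain, obtained by sliding the four cycles up the imaginary axis into one fiber and capping off there.

A holomorphic $5$-form on $W$ is $g(\tau)\,d\tau\,dz_1\cdots dz_4$ with $g$ a cusp form of weight $6$. Its integral over this chain is
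\[
\pm4\sum_{m=1}^4n_m\int_{imc}^{i\infty}g(\tau)\big(\tau^2+m^2c^2\big)^2d\tau .
\]
This tends to zero as $c\to\infty$. If $g$ has leading term $e^{2\pi i\kappa\tau}$, the term $m=1$ is asymptotic to a nonzero multiple of $c^2e^{-2\pi\kappa c}$, and the others are $O(c^2e^{-4\pi\kappa c})$. Hence the Abel--Jacobi images of the cycles $u_*\fz_c$ have lifts to $(F^6H^{11})^*$ which tend to zero and are nonzero for large $c$. In particular, no nonzero integer kills them for infinitely many $c$.

\emph{Step 3: bounded torsion.} Suppose that $\aj(u_*\fz_c)=0$ whenever $c$ is a power of $2$. Choose a number field $k_0\supset K$ over which $W$ and $Y$ are defined and $u_*$ is Galois equivariant. The cycle $\fz_c$ is defined over an extension $k_c\supset k_0$ whose degree over the ring class field of $K$ of conductor $12c$ is bounded independently of $c$.

The extension $u_*\aj(\fz_c)$ has an integral structure and an action of $\mathrm{Gal}(\bar\QQ/k_c)$. For reasons of weight, no open subgroup fixes a nonzero vector of $H_\ZZ\otimes\QQ_\ell$. So the splitting of the extension is fixed by all of $\mathrm{Gal}(\bar\QQ/k_c)$. Comparing it with an integral lift of $1$ shows that the Abel--Jacobi image of $u_*\fz_c$ is a torsion point, given by an element of $H_\ZZ\otimes\QQ/\ZZ$ fixed by $\mathrm{Gal}(\bar\QQ/k_c)$.

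Let $p\equiv3\pmod4$ be a large prime, so that $\Phi\times Y$ has good reduction above $p$. The ideal $(p)$ of $K$ splits completely in all our ring class fields. So the residue fields of the $k_c$ above $p$ lie in one finite field $\mathbb{F}_q$. The prime-to-$p$ part of our torsion point is then killed by $\det(1-\mathrm{Frob}_q)$. By Deligne's proof of the Weil conjectures, this is a nonzero element of $\ZZ[1/p]$ independent of $\ell$. Using two such primes bounds the order of the torsion point independently of $c$. This contradicts Step~2, so we may take $\xi=u_*\fz_c$ for some $c$.
\end{proof}

Fix $y_0\in Y$, and write $\xi_y\in\CH^6(\Phi)$ for the fiber of $\xi$ over $y$. Since $H^{11}(\Phi)=0$, subtracting $\xi_{y_0}\times Y$ does not change $\aj(\xi)$. We therefore assume $\xi_{y_0}=0$, so that every $\xi_y$ is algebraically equivalent to zero.

\begin{Theorem}\label{thmW}
The cycles $\fP_*\xi_y\in\CH^4(\CA^4)$, $y\in Y$, are algebraically equivalent to zero. Their restrictions to a very general fiber $A^4$ span a subspace of $\CH^4(A^4)$ of uncountable dimension.
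\end{Theorem}

\begin{proof}
The restrictions define a homomorphism from the Jacobian of $Y$ to $\CH^4(A^4)$, which is nonzero by Proposition~\ref{crit}. Its kernel is a countable union of proper closed subvarieties, so its image is uncountable.
\end{proof}

\section{Level structures and the Kummer case}\label{S4}

The cycles of Theorem~\ref{thmW} live on a congruence cover, whereas the conjecture concerns the moduli stack itself. In this section we show that the automorphisms of a variety of Kummer type supply the required level structure.

\subsection{Translations}\label{S4.1}

Let $S$ be an abelian surface, let $N=n+1$ be a multiple of $16$, and let $X_0=K_n(S)$ be the generalized Kummer variety. The automorphisms of $X_0$ acting trivially on $H^2$ form the group $S[N]\rtimes\{\pm1\}$ \cite{BNS}, and they deform with $X_0$ \cite{HT}. So every deformation $X$ has a group of \emph{translations} $T\cong(\ZZ/N)^4$, and these groups form a local system in families. The group $T$ acts trivially on $H^3(X)$, which has dimension $8$ and for $X_0$ comes from the Hilbert scheme $S^{[N]}$ \cite{GS}.

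Let $S_0\subset S^N$ be the kernel of the sum map, and $S_0^\circ\subset S_0$ the complement of the diagonals, which have real codimension $4$. Then $X_0^\circ=S_0^\circ/\fS_N$ is the complement of the exceptional divisor in $X_0$. A class $\alpha\in H^k(S,\ZZ)$ induces, through the symmetric product, a class $\mu(\alpha)\in H^k(X_0,\ZZ)$ whose pullback to $S_0^\circ$ is $\sum\mathrm{pr}_j^*\alpha$. With its Beauville--Bogomolov form,
\[
\Lambda:=H^2(X_0,\ZZ)=\mu(H^2(S,\ZZ))\oplus\ZZ\delta=\mathrm{U}^3\oplus\langle-2N\rangle,
\]
where $\mathrm{U}$ is the hyperbolic plane and $2\delta$ is the class of the exceptional divisor.

\begin{Lemma}\label{torsion}
The torsion subgroup of $H_2(X_0,\ZZ)$ is killed by $8$.\footnote{For odd $N$ it is zero \cite{HV}, but we need $N$ even.}
\end{Lemma}

\begin{proof}
Since $H_2(X_0,X_0^\circ;\ZZ)$ is free, the torsion comes from $H_2(X_0^\circ,\ZZ)$. We have $H_1(S_0,\ZZ)=H_1(S,\ZZ)\otimes R$, with $R$ the root lattice of type $A_{N-1}$. The group $H_2(\fS_N,\ZZ)$ is killed by $2$, and so is $H_1(\fS_N,R)$, by the sequence $0\to R\to\ZZ^N\to\ZZ\to0$. Hence $4H_2(X_0^\circ,\ZZ)$ comes from the coinvariants of $H_2(S_0,\ZZ)$.

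For roots $a,b$, the reflection in $a$ gives the relation $2(u\otimes a)\wedge(v\otimes b)=(a,b)\,(u\otimes a)\wedge(v\otimes a)$ in the coinvariants. So $8H_2(X_0^\circ,\ZZ)$ lies in the image of $\bigwedge^2H_1(S,\ZZ)$ under $u\wedge v\mapsto(u\otimes a)\wedge(v\otimes a)$, for one fixed root $a$. Pairing with the $\mu(\alpha)$ shows that this image is torsion-free in $H_2(X_0,\ZZ)$.
\end{proof}

\begin{Lemma}\label{congr}
Let $\gamma$ be the monodromy along a loop in a family of deformations of $X_0$, acting by $\gamma_2$ on $\Lambda$ and by $\gamma_3$ on $H^3$. If $\gamma$ acts trivially on $T$, then
\begin{enumerate}
\item[$(i)$] $(\gamma_2-1)\Lambda\subset N\mathrm{U}^3\oplus\ZZ\delta$;
\item[$(ii)$] $\det(\gamma_3-1)$ is divisible by $N/16$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The monodromy is induced by a diffeomorphism of $X_0$ commuting with $T$. We construct two pairings with values in $\RR/\ZZ$ which it must preserve. Integral cohomology classes are represented by $T$-invariant closed forms.

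$(i)$ Given $\tau,\tau'\in T$, choose paths $c,c'$ from a point $p$ to $\tau p$ and $\tau'p$. Let $\langle\alpha,\tau,\tau'\rangle$ be the integral of $\alpha\in\Lambda$ over a $2$-chain with boundary $c+\tau c'-\tau'c-c'$. By Stokes' theorem it is independent of all choices.\footnote{For the class of a line bundle this is the commutator pairing computed by O'Grady \cite{OG3}.} We may compute it on $S_0^\circ$, with linear chains in general position. For $u\in H_1(S,\ZZ)$, the element $u/N$ of $T$ acts on $S_0$ as translation by
\[
\tilde u=(u/N-u,u/N,\dots,u/N).
\]
Integrating over a parallelogram gives $\langle\mu(\alpha),u/N,v/N\rangle=-\alpha(u,v)/N$ and $\langle\delta,\cdot,\cdot\rangle=0$. So the kernel of the pairing in $\Lambda$ is $N\mathrm{U}^3\oplus\ZZ\delta$, and $(i)$ follows.

$(ii)$ By Lemma~\ref{torsion}, $T$ fixes every $x\in8H_2(X_0,\ZZ)$. Represent $x$ by a cycle $\Sigma$, and let $\langle\beta,\tau,x\rangle$ be the integral of $\beta\in H^3(X_0,\ZZ)/\text{torsion}$ over a chain with boundary $\tau\Sigma-\Sigma$. This is well defined and additive in $\beta$ and $x$. It is killed by $N$, since the translates of the chain by $1,\tau,\dots,\tau^{N-1}$ add up to a cycle.

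Let $x_0$ be the class of the $2$-torus in $S_0^\circ$ spanned by $(0,v,-v,0,\dots)$ and $(0,v',-v',0,\dots)$. Choose $\beta_0\in H^3(S,\ZZ)$ and $u,v,v'$ with $\beta_0(u,v,v')=1$. Sweeping the torus along $\tilde u$ gives $\langle\mu(\beta_0),u/N,8x_0\rangle=\pm16/N$.

Since $\delta(x_0)=0$, part $(i)$ shows that $\gamma x_0-x_0$ is divisible by $N$ modulo torsion. Hence the homomorphism $\langle\cdot,u/N,8x_0\rangle$ is $\gamma_3$-invariant. So the cokernel of $\gamma_3-1$ has a cyclic quotient of order divisible by $N/16$.
\end{proof}

\subsection{Monodromy}\label{S4.2}

Now let $N=M^2$. Choose a standard basis $e,f$ of the third copy of $\mathrm{U}$, and put $h=e+Nf$ and $g=e-Nf$. Take $S$ so that $h$ is a polarization of $S$. A general small deformation $(X,h)$ of $(X_0,h)$ is a polarized hyper-K\"ahler variety. Let $\CF$ be the component of the moduli stack containing it. The lattice $h^\perp=\mathrm{U}^2\oplus\ZZ g\oplus\ZZ\delta$ has finite index in
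\[
\Lambda_0=\mathrm{U}^2\oplus\ZZ\tfrac gM\oplus\ZZ\tfrac\delta M\cong\mathrm{U}^2\oplus\langle-2\rangle^2,
\]
which does not depend on $M$. The group $\mathrm{Spin}(\Lambda_0\otimes\QQ)$ is the quasi-split outer form of $\mathrm{SL}_4$ attached to $K$. We identify it with $G$ once and for all.

By \cite{LL}, the Lie algebra $\mathfrak{so}(H^2(X))$ acts canonically on the cohomology of $X$, and its real points contain the operator defining the Hodge decomposition. As $H^3(X)$ has dimension $8$ and odd weight, it is the spin representation. Restricting to $\mathfrak{so}(h^\perp)$, we get an isomorphism $H^3(X)(1)\cong V$ of $G$-modules (cf.\ \cite{OG2,Ma}). After changing the marking by $-1$ on the first copy of $\mathrm{U}$ if necessary, the Hodge structure is a point of $D$. By the local Torelli theorem, the resulting period map is a local isomorphism. For $\gamma\in\pi_1(\CF)$, the operator $\gamma_3$ preserves the polarization of $V$ and normalizes $G$, on which it induces the same automorphism as $\gamma_2$.

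\begin{Proposition}\label{level}
Let $M$ be sufficiently divisible. If $\gamma\in\pi_1(\CF)$ acts trivially on $T$, then either $\gamma_3\in\Gamma$, or $\gamma_3$ exchanges the two summands $V_+$ and $V_-$ of $V_\CC$.
\end{Proposition}

\begin{proof}
By Lemma~\ref{congr}$(i)$, $\gamma_2^{\pm1}-1$ sends $h^\perp$ into $N\mathrm{U}^2\oplus N\ZZ g\oplus\ZZ\delta$. Since $g$ and $\delta$ have the same square, the coefficient of $\delta$ in $\gamma_2g$ equals the coefficient of $g$ in $\gamma_2^{-1}\delta$, and so is divisible by $N$. It follows that $\gamma_2$ preserves $\Lambda_0$, and is congruent modulo $M$ to a matrix $\mathrm{diag}(1,\dots,1,*)$. If $\det\gamma_2=-1$, then $\gamma_2$ induces an outer automorphism of $G$, and $\gamma_3$ exchanges $V_\pm$. Otherwise $\gamma_2\in\mathrm{SO}(\Lambda_0)$ is congruent to $1$ modulo $M$, and $\gamma_3\in\mathrm{U}(V)$.

Since $\Gamma$ is a congruence subgroup, there is a finite set of primes $\Sigma\ni2$ with the following property. An element of $G(\QQ)$ lies in $\Gamma$ as soon as it is close enough to $1$ at each $p\in\Sigma$ and maps into $\mathrm{SO}(\Lambda_0\otimes\ZZ_p)$ at all other $p$. Take $M$ divisible by high powers of the primes in $\Sigma$.

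For $p\in\Sigma$, the element $\gamma_2$ lifts to some $g_p\in G(\QQ_p)$ close to $1$. Then $\gamma_3=\lambda_pg_p$, where $\lambda_p$ commutes with $G$ and is therefore an element of norm one in $K\otimes\QQ_p$. As $\gamma_3$ preserves a lattice, $\lambda_p^4=\det_K\gamma_3$ is a unit of $\ZZ[i]$. So $\lambda_p$ lies in a finite set independent of $M$. If $\lambda_p\neq1$, then $\det(\gamma_3-1)$ is $p$-adically close to the nonzero number $\mathrm{Nm}(\lambda_p-1)^4$. For $M$ sufficiently divisible this contradicts Lemma~\ref{congr}$(ii)$. Hence $\gamma_3=g_p$ for all $p\in\Sigma$. So $\gamma_3$ lies in $G(\QQ)$ and lifts $\gamma_2$, and therefore $\gamma_3\in\Gamma$.
\end{proof}

\subsection{The counterexample}\label{S4.3}

\begin{Lemma}\label{graphs}
The intersection matrix of the graphs $\mathrm{gr}(\tau)\subset X\times X$, $\tau\in T$, is invertible.
\end{Lemma}

\begin{proof}
The entry for $(\tau,\tau')$ is the Euler characteristic of the fixed locus of $\tau-\tau'$, and may be computed on $X_0$. If $\tau$ has order $d$, the $\tau$-invariant subschemes of length $N$ are the pullbacks of subschemes of length $k=N/d$ on $S'=S/\langle\tau\rangle$. The isogeny $S'\to S$ induced by multiplication by $d$ has degree $d^3$. So the fixed locus in $X_0$ consists of $d^3$ copies of $K_{k-1}(S')$. Each has Euler characteristic $k^3\sum_{j\mid k}j$ \cite{GS}. As a function of $\tau$, the Euler characteristic of the fixed locus is thus
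\[
\sum_{j\mid N}\frac{N^4}{j}\,\mathbf{1}_{T[j]}(\tau).
\]
Indicator functions of subgroups have nonnegative Fourier transform, and that of the trivial subgroup is positive. So the matrix is positive definite.
\end{proof}

\begin{Theorem}\label{thmK}
Let $M$ be sufficiently divisible, and let $X$ be a very general fiber of $\CX\to\CF$. The generically defined, algebraically trivial cycles on $X^{12}$ span a subspace of $\CH^*(X^{12})$ of uncountable dimension. In particular, $\CX^m\to\CF$ fails the Franchetta property for every $m\geq12$.
\end{Theorem}

\begin{proof}
Markman \cite{Ma} proved that the Abel--Jacobi map $\CH^2(X)_{\rm alg}\to J^3(X)$ is surjective for every projective $X$ of Kummer type. Equivalently, a cycle on $J^3(X)\times X$ induces the identification $H_1(J^3(X))=H^3(X)$ \cite{Vo}. Its transpose, composed with multiplication by $h^{2n-3}$, gives an isomorphism $H^3(X)\to H^1(J^3(X))$. Composing with isogenies and polarizations, we see that any isomorphism of Hodge structures $H^1(A)\cong H^3(X)(1)$ is algebraic, and so is its inverse.

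By spreading out, we can therefore choose a dense open substack of $\CF$ and a connected finite \'etale Galois cover $U$ of it by a variety, with group $\Pi$, such that:
\begin{itemize}
\item the local system $T$ is constant on $U$;
\item the monodromy of $H^3$ lies in $\Gamma$, so that $U$ is an \'etale neighborhood of $\Sh_\Gamma$;
\item there are relative correspondences $\mathfrak{a}$ from $\CA_U$ to $\CX_U$ and $\mathfrak{b}$ from $\CX_U$ to $\CA_U$, inducing the given isomorphism $\VV\cong H^3(1)$ and its inverse.
\end{itemize}

Let $\Pi_1\subset\Pi$ be the subgroup acting trivially on $T$, and put
\[
\fP_X=\sum_{\sigma\in\Pi_1}\sigma^*\big(\mathfrak{a}^{\otimes4}\circ\fP\big)\in\CH^{12}(\Phi\times\CX^4_U),\qquad z_y=\fP_{X*}\xi_y\in\CH^8(\CX^4_U).
\]
All the correspondences involved preserve the Leray filtration over $U$. So $\mathfrak{b}^{\otimes4}\circ\fP_X$ sends $\omega$ to a class whose component in $H^2(U,\bS)$ is $\sum_{\sigma\in\Pi_1}\sigma^*\varphi$. By Proposition~\ref{level}, each $\sigma^*\varphi$ either equals $\varphi$ or lies in $H^2(U,\bS_-)$. The sum is therefore nonzero. By Proposition~\ref{crit}, $\mathfrak{b}^{\otimes4}_*z_y$, and hence $z_y$, is nonzero on a very general fiber for very general $y$. As in Theorem~\ref{thmW}, the restrictions of the $z_y$ to a very general fiber $X^4$ span a space of uncountable dimension.

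It remains to descend from $U$ to $\CF$. Choose a basis $\tau_1,\dots,\tau_4$ of $T$, and let $\mathfrak{c}=\mathrm{gr}(\tau_1)\times\dots\times\mathrm{gr}(\tau_4)\subset\CX^8_U$. Its stabilizer in $\Pi$ is $\Pi_1$, which also fixes $z_y$. So the cycle
\[
Z_y=\sum_{\sigma\in\Pi/\Pi_1}\sigma^*z_y\times\sigma^*\mathfrak{c}\ \in\ \CH^*(\CX^{12}_U)
\]
is $\Pi$-invariant. It descends to the open substack, and extends by closure over $\CF$. Its restriction to $X^{12}$ is thus generically defined, and it is algebraically trivial because $\xi_y$ is.

The $\sigma^*\mathfrak{c}$ are distinct products of graphs. By Lemma~\ref{graphs}, there is a cycle on $X^8$ which has intersection number $1$ with $\mathfrak{c}$ and $0$ with the other $\sigma^*\mathfrak{c}$. Intersecting $Z_y|_{X^{12}}$ with it and projecting to $X^4$ gives back $z_y|_{X^4}$. So the $Z_y|_{X^{12}}$ also span a space of uncountable dimension. For $m>12$, pull these cycles back along a projection $X^m\to X^{12}$, which is injective on Chow groups.
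\end{proof}

\end{document}
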